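# Exact scaling of the energies and radii of van der Waals clusters in the unitary regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study bosonic clusters at infinite scattering length, for a class of pair potentials which contains the hard-core van der Waals potential. We prove that the energies obey $E_n=-\kappa_*^2e^{-2\pi n/s_N}[1+O(e^{-\pi n/s_N})]$, with $s_N$ independent of the potential. For three atoms this holds for the full Schrödinger equation, for which only the leading term of the number of levels had been proved. For every larger $N$ it holds for the two-body correlated Faddeev equations, without basis truncation or adiabatic approximation. We also obtain the limiting wave functions and radii, and bounds on $s_N$ which are asymptotically exact for large $N$.

## 1. Introduction

The spectrum of a few bosons with resonant interaction has been a central problem of few-body physics since Efimov predicted an infinite series of trimers with a constant energy ratio [1]. The prediction is well supported by zero-range theory, computation and experiment [2,3]. Ground states of larger clusters have been studied extensively by Monte Carlo methods and effective field theory [4].

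Series of excited states have also been reported for $N>3$ when only two-body correlations are retained [5–7]. Lekala et al. [8] treated the hard-core van der Waals potential by the potential harmonic expansion in the adiabatic approximation. For $N=4,\dots,7$ they fitted the energies to $e^{-B_Nn}$ and the radii to $e^{C_Nn}$, and found $C_N/B_N$ between 0.41 and 0.47. Such fits do not decide whether the exponential law is exact, or what its exponents are.

The law has lacked a proof for ordinary pair potentials even at $N=3$. Yafaev [9] proved that there are infinitely many levels. Sobolev [10] and Tamura [11] proved that the number of levels below $E$ is asymptotically proportional to $|\ln|E||$, and Gridnev [12] treated the count close to resonance. These results do not control the ratio of consecutive energies. That ratio has been derived rigorously in zero-range models: by Minlos and Faddeev [13], by Fermi, Ferretti and Teta with a three-body hard core [14], and in the Born–Oppenheimer approximation [15]. Both [14] and [15] note that such a derivation is missing from the work on pair potentials, and we know of no later one.

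In the present work we prove that

$$E_n=-\kappa_*^2\,e^{-2\pi n/s_N}\left[1+O(e^{-\pi n/s_N})\right],\qquad n\to\infty, \tag{1}$$

where $E_0\le E_1\le\dots$ are all the negative energies, counted with multiplicity, and $\kappa_*>0$ depends on $N$ and on the potential. Equation (1) holds for the exact three-boson Hamiltonian, and for the potential harmonic Hamiltonian of [8] with any $N\geq3$.

Several ingredients are borrowed. The hyperspherical picture is that of [1,16], and the zero-range equation for $s_N$ is due to Efimov for $N=3$ and to Sogo et al. [6] for general $N$. Naidon, Endo and Ueda [17] dressed the zero-range channel function with the two-body wave function as an ansatz. Case [18] used orthogonality to fix the spectrum of the $1/r^2$ potential. The localization and weighted estimates are of standard type [19]. What is new is the control of all other channels and of the short-distance region, uniformly as $E\to0$.

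Section 2 defines the Hamiltonians and treats the hyperangular motion. Section 3 proves Eq. (1), derives the structural properties and compares them with earlier work. Section 4 gives our conclusions.

## 2. Many-body Hamiltonian and hyperangular motion

We set $\hbar^2/m=1$. The Jacobi vectors

$$\vec\zeta_i=\sqrt{\tfrac{2i}{i+1}}\Big(\vec r_{i+1}-\tfrac1i\sum_{j\le i}\vec r_j\Big),\qquad i=1,\dots,N-1,$$

form a point $r\omega$ of $\mathbb R^d$, $d=3N-3$. Here $r$ is the hyperradius and $\omega$ lies on the unit sphere $S$, which is given total measure one. The scalar product and norm of $L^2(S)$ are $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_S$. We put $\nu=(3N-5)/2$ and $M=N(N-1)/2$.

The separation vector of a pair $e$ is $rx_e$, where $x_e\in\mathbb R^3$ is an orthogonal projection of $\omega$. We write $\sigma_e=|x_e|=\sin\alpha_e$. Wave functions are real and symmetric under permutations. Constants $C,c>0$ depend only on $N$ and the potential.

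The potential has a hard core of radius $r_c\ge0$. Outside the core it satisfies $|V(x)|\le C(1+x)^{-p}$ with $p>3$. The core is imposed as a constraint, and we set $V=0$ inside it. Unitarity without a bound dimer means that there is a function $u$ with

$$-u''+Vu=0\ \text{ and }\ u>0\ \text{ for }x>r_c,\qquad u(r_c)=0,\qquad u(\infty)=1. \tag{2}$$

We set $u=0$ in the core. For $V=-C_6/x^6$ one has $u\propto\sqrt x\,J_{-1/4}(\sqrt{C_6}/2x^2)$, and $r_c$ is its largest zero. Integrating (2) from infinity gives

$$|u-1|+|xu'|+|x^2V|\le C\eta(x),\qquad \eta(x)=(1+x)^{2-p}, \tag{3}$$

and $\eta$ is bounded and integrable on $(0,\infty)$.

Let $P_e$ be the average over all hyperangles at fixed $r$ and $\sigma_e$. It is an orthogonal projection which commutes with the Laplacian. The Hamiltonian is defined by the closed form

$$h[\Psi]=\int|\nabla\Psi|^2+\sum_e\int V(r\sigma_e)\,|\Pi_e\Psi|^2 \tag{4}$$

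on those $\Psi\in H^1(\mathbb R^d)$ for which $\Pi_e\Psi=0$ when $r\sigma_e<r_c$. We treat two cases together.

- **Case E:** $N=3$ and $\Pi_e=1$. This is the exact three-boson problem.
- **Case P:** $N\ge3$ and $\Pi_e=P_e$. This is the $l=0$ potential harmonic problem [8,20].

Indeed, the coupled equations of [8] are the expansion of $(-\Delta-E)\phi_e=-VP_e\sum_{e'}\phi_{e'}$ in potential harmonics. Their sum over $e$ is the eigenvalue equation of (4) for $\Psi=\sum_e\phi_e$, and the hard core is the limit of a high barrier.

Put $r=e^t$ and $\Psi=r^{-\nu}\psi(t,\omega)$, and denote $\partial_t$ by a dot. With $V_t(\sigma)=e^{2t}V(e^t\sigma)$,

$$h[\Psi]+\kappa^2\|\Psi\|^2=Q[\psi]:=\int\Big(\|\dot\psi\|_S^2+a_t[\psi]+\kappa^2e^{2t}\|\psi\|_S^2\Big)dt, \tag{5}$$

$$a_t[\psi]=\|\nabla_S\psi\|_S^2+\nu^2\|\psi\|_S^2+\sum_e\langle\Pi_e\psi,V_t(\sigma_e)\Pi_e\psi\rangle .$$

A symmetric function in $H^1(S)$ is called admissible if it obeys the core constraint at the given $t$.

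### 2.1 The scaling exponent

For $s\geq0$ let $L=-\Delta_S+\nu^2+s^2$. On functions of $\sigma=\sigma_e$,

$$\Delta_S=(1-\sigma^2)\partial_\sigma^2+\big[2/\sigma-(d-1)\sigma\big]\partial_\sigma. \tag{6}$$

With $a=(\nu+is)/2$, the solution of $L\varphi=0$ which is regular at $\sigma=1$ is

$$\varphi(\sigma)=\frac{|\Gamma(a)|^2}{\sqrt\pi\,\Gamma(\nu-\frac12)}\,{}_2F_1\big(a,\bar a;\nu-\tfrac12;1-\sigma^2\big)=\frac1\sigma-\beta_\nu(s)+O(\sigma),$$

where $\beta_\nu(s)=2|\Gamma(a)/\Gamma(a-\frac12)|^2$. The hypergeometric series and its Euler transform have positive coefficients. Hence $\varphi$ decreases and $0<\varphi\le1/\sigma$.

On the subsphere $x_e=0$ we have $\sigma_{e'}=\gamma z$, where $\gamma=\sqrt3/2$ if the two pairs share an atom and $\gamma=1$ otherwise. For $N=3$, $z=1$. For $N\ge4$, $z$ has the density

$$c_Nz^2(1-z^2)^{\nu-3},\qquad c_N=\frac{4\Gamma(\nu-\frac12)}{\sqrt\pi\,\Gamma(\nu-2)}.$$

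Let $\bar\varphi_\gamma$ be the mean of $\varphi(\gamma z)$. The exponent $s_N$ is the positive root of the zero-range condition [1,6]

$$\beta_\nu(s)=2(N-2)\,\bar\varphi_{\sqrt3/2}+\tfrac12(N-2)(N-3)\,\bar\varphi_1 . \tag{7}$$

For $N=3$ this reads $s\cosh(\pi s/2)=(8/\sqrt3)\sinh(\pi s/6)$, with Efimov's root $s_3\approx1.00624$. We now show that a root exists for all $N$.

The function $v=\varphi\sin\alpha\cos^{\nu-1}\alpha$ satisfies

$$v''=\big[s^2+(\nu-1)(\nu-2)/\cos^2\alpha\big]v,\qquad v(0)=1,\quad v'(0)=-\beta_\nu,\quad v(\pi/2)=0 .$$

With $\lambda^2=s^2+(\nu-1)(\nu-2)$, the maximum principle gives $v\le e^{-\lambda\alpha}$. Thus $\beta_\nu\ge\lambda$ for every real $\nu\geq2$. Since $\beta_\nu\beta_{\nu+1}=s^2+(\nu-1)^2$, we obtain

$$\lambda\le\beta_\nu\le\sqrt{s^2+(\nu-1)^2}. \tag{8}$$

Integrating $L\varphi=0$ gives $\int_0^1\varphi\,\sigma^2(1-\sigma^2)^{\nu-3/2}d\sigma=1/(s^2+\nu^2)$. Therefore

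$$\bar\varphi_\gamma\ge\bar\varphi_1\ge\frac{c_N}{s^2+\nu^2}\qquad(N\ge4). \tag{9}$$

As $s\to\infty$, the left side of (7) diverges and the right side stays bounded. At $s=0$ the right side is at least $(M-1)c_N/\nu^2$, and this exceeds $\beta_\nu(0)$:

- For $N=4$ it is $320/(49\pi)>2.07$, while $\beta_\nu(0)=2\Gamma(\frac74)^2/\Gamma(\frac54)^2<2.06$.
- For $N=5$ it is $4.725$, while $\beta_\nu(0)\le4$.
- For $N\ge6$, use $M-1=(2\nu-1)(\nu+4)/9$ and $c_N\ge4\pi^{-1/2}(\nu-2)\sqrt{\nu-3/2}$, which follows from log-convexity of $\Gamma$. The quantity is then at least $\frac{8}{9\sqrt\pi}(\nu-1)\sqrt{\nu-3/2}>\nu-1$.

A positive root thus exists by continuity. From now on $s$ denotes such a root. Its uniqueness is shown in Sec. 2.3.

### 2.2 The channel function

For a function $g(\sigma)$ put $\mathcal Rg=\sum_{e'\ne e}P_e\,g(\sigma_{e'})$. There is a $\sigma_1>0$ such that, if $g$ is integrable and supported in $\sigma\le\sigma_1$, then $\mathcal Rg$ is smooth on $|x_e|\le\sigma_1$ and

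$$\|\mathcal Rg\|_{C^2(|x_e|\le\sigma_1)}\le C\|g\|_{L^1(S)}. \tag{10}$$

For $N=3$ the tubes $\sigma_e\le\sigma_1$ are disjoint and the left side vanishes. For $N\ge4$, the vectors $(x_e,x_{e'})$ have a joint density proportional to $(1-q)^{(d-8)/2}$, where $q$ is a positive quadratic form. This density is smooth near the origin. Each term of $\mathcal Rg$ is a conditional expectation with respect to it, and (10) follows.

Let $\Phi=\sum_e\varphi(\sigma_e)$ and $F_e=\Pi_e\Phi$. The difference $F_e-\varphi(\sigma_e)$ is smooth near $x_e=0$. In case P this follows from (10), on splitting $\varphi$ into a smooth part and a part supported near zero. At $x_e=0$ the difference equals the right side of (7). Hence, for small $\sigma=\sigma_e>0$,

$$F_e=\sigma^{-1}+O(\sigma),\qquad\partial_\sigma F_e=-\sigma^{-2}+O(1),\qquad LF_e=O(1). \tag{11}$$

Fix a smooth cutoff $\chi(\sigma)$ with small support, equal to one near zero. Put $\varepsilon=e^{-t}$ and $u_t=u(\sigma/\varepsilon)$, and define for large $t$

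$$\tilde\Phi_t=\Phi+\sum_e\big[g_e+(\chi y)(\sigma_e)\big],\qquad g_e=\chi\,(u_t-1)F_e .$$

In case E we take $y=0$. In case P we let $y$ solve $y=-\mathcal R(g_e+\chi y)$ on $\sigma\le\sigma_1$. By (10) this is a contraction in the maximum norm when the support of $\chi$ is small. By (3), $g_e$ and $\dot g_e$ are $O(\varepsilon)$ in $L^1$, so $y$ and $\dot y$ are $O(\varepsilon)$ in $C^2$.

In both cases $\Pi_e\tilde\Phi_t=u_tF_e$ exactly wherever $\chi=1$, so the core constraint holds. Moreover, $\varphi(\sigma_e)+g_e$ is the sum of the Lipschitz function $\chi u_tF_e$ and a smooth function. Hence $\tilde\Phi_t$ is admissible.

We integrate by parts against an admissible $\xi$. The surface terms at the core vanish because $\Pi_e\xi=0$ there. This gives

$$a_t(\tilde\Phi_t,\xi)+s^2\langle\tilde\Phi_t,\xi\rangle=\sum_e\langle D_e,\xi\rangle,\qquad D_e=L(g_e+\chi y)+V_t\,\Pi_e\tilde\Phi_t,$$

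with $L$ taken pointwise. Outside the core and where $\chi=1$, Eq. (6) and $\partial_\sigma^2u_t=V_tu_t$ give

$$\begin{aligned}D_e-Ly={}&(u_t-1)LF_e+\sigma^2V_tu_tF_e\\&-\partial_\sigma u_t\Big[2(1-\sigma^2)\partial_\sigma F_e+\Big(\frac2\sigma-(d-1)\sigma\Big)F_e\Big].\end{aligned}$$

The singular terms in the bracket cancel by (11), so the bracket is bounded. By (3) the whole expression is $O(\sigma^{-1}\eta(\sigma/\varepsilon))$. The same bound holds inside the core, where only the first term remains. Where $\chi\ne1$, $D_e$ has $L^2$ norm $O(\varepsilon)$.

The measure near $\sigma=0$ behaves as $\sigma^2d\sigma$. Consequently $\|D_e\|_S^2=O(\varepsilon)$ and $\langle D_e,\tilde\Phi_t\rangle=\langle D_e,\Pi_e\tilde\Phi_t\rangle=O(\varepsilon)$. The functions $g_e$ and $\dot g_e$ are also $O(\sigma^{-1}\eta(\sigma/\varepsilon))$.

Let $\Phi_t$ and $\Phi_\infty$ be $\tilde\Phi_t$ and $\Phi$ normalized to one. We have shown that

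$$a_t(\Phi_t,\xi)=-s^2\langle\Phi_t,\xi\rangle+\langle D_t,\xi\rangle, \tag{12}$$

$$\|D_t\|_S+\|\dot\Phi_t\|_S+\|\Phi_t-\Phi_\infty\|_S\le Ce^{-t/2},\qquad|\langle D_t,\Phi_t\rangle|\le Ce^{-t}. \tag{13}$$

### 2.3 The remaining channels

We first consider a single pair. If $g\in H^1(S)$ vanishes in the core of $e$ and for $\sigma_e\ge\delta$, where $\delta\le1/2$, then

$$\int_S\big(|\partial_\alpha g|^2+V_tg^2\big)\ge(c\delta^{-2}-C)\|g\|_S^2 . \tag{14}$$

By density we may take $g$ smooth and supported in $\varepsilon r_c<\sigma<\delta$. Fix the other angles and put $v=mg$ with $m^2=\sigma^2(1-\sigma^2)^{\nu-1/2}$. Both $m''/m$ and $\sigma^2V_t$ are bounded. Up to a constant factor and an error $O(\int v^2d\sigma)$, the integral over $\sigma$ is therefore

$$I=\int(v'^2+V_tv^2)\,d\sigma=\int u_t^2\,|(v/u_t)'|^2d\sigma .$$

Since $u(x)$ is comparable to $\min(x-r_c,1)$, we have $u(x)\le Cu(x')$ for $x\le x'$. The Schwarz inequality then gives $v(\sigma)^2\le I\,u_t(\sigma)^2\int_\sigma^\delta u_t^{-2}\le C\delta I$. Integration over $\sigma$ proves (14).

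Now fix a small $\delta<\sigma_1$. Let $\psi$ be admissible and invariant under spatial rotations, and impose the single linear condition $P_e\psi=0$ at $\sigma_e=\delta$. By symmetry this condition is the same for all pairs. We claim that

$$a_t[\psi]\ge(\nu^2-o(1))\|\psi\|_S^2,\qquad t\to\infty. \tag{15}$$

Since $V_t=O(\varepsilon)$ where $\sigma$ is bounded away from zero, the potential in such regions may be dropped.

*Case P.* Let $g=P_e\psi$ for $\sigma<\delta$ and $g=0$ otherwise. Expanding $\|\nabla_S(\psi-\sum_eg(\sigma_e))\|_S^2\ge0$ gives

$$\|\nabla_S\psi\|_S^2\ge M\|\nabla_Sg\|_S^2+M\langle g,\Delta_S\mathcal Rg\rangle\ge M\big(\|\nabla_Sg\|_S^2-C\|g\|_S^2\big),$$

where we used (10). Adding the potential and applying (14) proves (15).

*Case E.* We keep only the kinetic energy inside the three disjoint tubes $\sigma_e<\delta$. In each tube the form splits between $P_e\psi$ and $\psi^\perp=\psi-P_e\psi$. The first part is nonnegative by (14).

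By rotational invariance, $\psi^\perp$ has zero mean over the direction of $x_e$. Its kinetic energy is therefore at least $\int(|\partial_\alpha\psi^\perp|^2+2\sigma^{-2}|\psi^\perp|^2)$. Put $\vartheta=\max\{0,\pi/2+\ln(\sigma/\delta)\}$. Then

$$|\partial_\alpha(\psi^\perp\cos\vartheta)|^2\le|\partial_\alpha\psi^\perp|^2+\sigma^{-2}|\psi^\perp|^2 .$$

Equation (14) applies to $\psi^\perp\cos\vartheta$, and the leftover potential $V_t\sin^2\vartheta$ is $O(\varepsilon)$. This proves (15).

By the min–max principle, the second eigenvalue of $a_t$ on invariant functions is at least $4-o(1)$. By (12) and (13), the first is then $-s^2+O(e^{-t/2})$, and its eigenfunction is within $O(e^{-t/2})$ of $\Phi_t$. In particular, the positive root of (7) is unique. We can also fix a large $T$ such that, for invariant admissible functions,

$$a_t[w]\ge3\|w\|_S^2\quad(w\perp\Phi_t,\ t\ge T),\qquad a_t[\psi]\ge-C\|\psi\|_S^2\quad(\text{all }t). \tag{16}$$

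It remains to consider $\psi$ orthogonal to the invariant functions. In case P, $P_e\psi=0$ and there is no binding.

In case E, split the gradient into parts tangent and normal to the rotation orbits. A rotation with unit angular velocity moves $\omega$ with speed at most one. The tangent part therefore contributes at least the squared angular momentum, which is at least $2\|\psi\|_S^2$. Let $\bar\psi$ be the root mean square of $\psi$ over rotations. By the Schwarz inequality, the normal part contributes at least $\|\nabla_S\bar\psi\|_S^2$. Hence

$$a_t[\psi]\ge a_t[\bar\psi]+2\|\psi\|_S^2\ge(2-s_3^2-o(1))\|\psi\|_S^2, \tag{17}$$

and $2-s_3^2>0$.

Finally, suppose that $a_t+\kappa^2e^{2t}\ge c$ for large $t$ in one of these sectors. Choose slowly varying cutoffs with $\theta_1(t)^2+\theta_2(t)^2=1$, where $\theta_1$ is supported in a ball and $\theta_2$ at large $t$. Then

$$Q[\psi]=Q[\theta_1\psi]+Q[\theta_2\psi]-\int(\dot\theta_1^2+\dot\theta_2^2)\|\psi\|_S^2\,dt .$$

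The outer part, with its share of the last term, is nonnegative. The inner part is a Dirichlet problem with a bounded potential. So $Q$ has only finitely many negative directions.

Taking $\kappa>0$ shows that the negative spectrum is discrete. Taking $\kappa=0$ with (17) shows that only finitely many bound states have nonzero angular momentum. These merely shift $n$ in (1), so we consider only invariant states below.

## 3. Results

### 3.1 Universal form of the cluster states

We use the norms

$$\|\psi\|_b^2=\int e^{2bt}\|\psi\|_S^2\,dt,$$

and likewise for functions of $t$ alone. The physical norm is $\|\psi\|_1=\|\Psi\|$, with scalar product $(\cdot,\cdot)_1$. For $t<T$ we set $\Phi_t=\Phi_T$.

Let $\Psi$ be an eigenfunction with energy $-\kappa^2\le0$. All constants below are independent of $\Psi$ and $\kappa$. By Hardy's inequality $\|\psi\|_{1/2}$ is finite, and we may test the eigenvalue equation with $\theta^2\psi$ for any bounded Lipschitz $\theta(t)$. This gives

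$$Q[\theta\psi]=\int\dot\theta^2\|\psi\|_S^2\,dt. \tag{18}$$

Take $\theta=\min(e^{bt},\Lambda)$, use (16) and let $\Lambda\to\infty$. Then

$$\|\dot\psi\|_b+\kappa\|\psi\|_{b+1}\le C\|\psi\|_b,\qquad b=\tfrac12,\,1,\,2. \tag{19}$$

**Elimination of the other channels.** Let $\chi_0(t)$ be smooth, zero for $t\le T+1$ and one for $t\ge T+2$. Write

$$\chi_0\psi=f(t)\Phi_t+w,\qquad w\perp\Phi_t .$$

Both terms lie in the form domain, because $\|\nabla_S\Phi_t\|_S\le Ce^t$ by (12). For every test function $\xi$,

$$Q(f\Phi_t+w,\xi)=\int\dot\chi_0\big(\langle\psi,\dot\xi\rangle-\langle\dot\psi,\xi\rangle\big)dt. \tag{20}$$

Take $\xi=\theta^2w$ with $\theta=\min(e^t,\Lambda)$. Since $|\dot\theta|\le\theta$, Eq. (16) gives

$$Q(w,\xi)\ge Y^2:=\|\partial_t(\theta w)\|_0^2+\|\theta w\|_0^2 .$$

Since $\xi\perp\Phi_t$ for every $t$,

$$Q(f\Phi_t,\xi)=\int\big(-\dot f\langle\dot\Phi_t,\xi\rangle+f\langle\dot\Phi_t,\dot\xi\rangle+f\langle D_t,\xi\rangle\big)dt .$$

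By (13) and (19), this expression and the right side of (20) are both bounded by $C\|\psi\|_{1/2}Y$. Letting $\Lambda\to\infty$ we obtain

$$\|w\|_1+\|\dot w\|_1\le C\|\psi\|_{1/2}. \tag{21}$$

Next take $\xi=g(t)\Phi_t$ in (20), and use $\langle\dot w,\Phi_t\rangle=-\langle w,\dot\Phi_t\rangle$. In the sense of distributions on the whole line,

$$-\ddot f-s^2f+\kappa^2e^{2t}f=G_0+\dot G_1. \tag{22}$$

Apart from the terms containing $\dot\chi_0$,

$$G_0=-f\big(\|\dot\Phi_t\|_S^2+\langle D_t,\Phi_t\rangle\big)-\langle\dot w,\dot\Phi_t\rangle-\langle w,D_t\rangle,\qquad G_1=-\langle w,\dot\Phi_t\rangle .$$

The omitted terms are supported in $[T+1,T+2]$ and bounded by $C(\|\psi\|_S+\|\dot\psi\|_S)$. Both $G_i$ vanish for $t<T$. Equations (13), (19) and (21) therefore give

$$\|G_0\|_b+\|G_1\|_b\le C\|\psi\|_{1/2},\qquad b=1,\ \tfrac32. \tag{23}$$

**The hyperradial equation.** For $\kappa>0$ let

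$$k_\kappa(t)=K_{is}(\kappa e^t),\qquad j_\kappa(t)=\operatorname{Re}I_{is}(\kappa e^t).$$

These solve the homogeneous form of (22) and have Wronskian one. For $b>0$, $\|k_\kappa\|_b$ is a constant multiple of $\kappa^{-b}$. With $t_0=-\ln\kappa$, a particular solution is

$$\rho(t)=j_\kappa(t)\int_t^\infty(k_\kappa G_0-\dot k_\kappa G_1)\,d\tau+k_\kappa(t)\int_{t_0}^t(j_\kappa G_0-\dot j_\kappa G_1)\,d\tau .$$

Put $x=\kappa e^t$ and $x'=\kappa e^\tau$. By the standard asymptotics of the Bessel functions, all four kernels are bounded on their ranges of integration by

$$C\Big(\frac{1+x'}{1+x}\Big)^{1/2}e^{-|x-x'|}.$$

Multiply this by the weight $e^{b(t-\tau)}$. For $\tau\ge t$ the product is at most $Ce^{-b|t-\tau|}$. The only other range is $t_0\le\tau\le t$, where it is at most $C\exp(b|t-\tau|-e^{|t-\tau|})$. Both bounds are integrable in $t-\tau$, so Young's inequality and (23) give

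$$\|\rho\|_1+\|\rho\|_{3/2}\le C\|\psi\|_{1/2}.$$

The difference $f-\rho$ solves the homogeneous equation and has finite norm $\|\cdot\|_1$. It is therefore $Ak_\kappa$ for some number $A$. Putting $R=\rho\Phi_t+w+(1-\chi_0)\psi$, we have

$$\psi=Ak_\kappa\Phi_t+R,\qquad\|R\|_1+\|\langle\Phi_t,R\rangle\|_{3/2}\le C\|\psi\|_{1/2}. \tag{24}$$

For $\kappa=0$ we use instead

$$\rho(t)=\int_t^\infty\big[s^{-1}\sin\big(s(t-\tau)\big)\,G_0+\cos\big(s(t-\tau)\big)\,G_1\big]d\tau ,$$

which obeys the same bounds. No nonzero sinusoid has finite norm $\|\cdot\|_1$, so $f=\rho$. Thus any zero-energy eigenfunction $z$ satisfies

$$\|\langle\Phi_t,z\rangle\|_{3/2}<\infty. \tag{25}$$

**The short-distance region.** We must exclude shallow states which remain concentrated at small $r$. We claim that, for small $\kappa>0$,

$$\|\psi\|_{1/2}\le C|A|\kappa^{-1/2}. \tag{26}$$

If this fails, there are eigenfunctions $\psi_m$ with $\kappa_m\to0$, $\|\psi_m\|_{1/2}=1$ and $A_m\kappa_m^{-1/2}\to0$. By (24), $\|\psi_m-R_m\|_{1/2}\to0$ and $\|R_m\|_1\le C$.

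Equation (18) with a radial cutoff, together with the boundedness of $V$, bounds $\Psi_m$ in $H^1$ on every ball. The region $t<-\tau$ contributes at most $Ce^{-\tau}$ to $\|\psi_m\|_{1/2}^2$, by Hardy's inequality. The region $t>\tau$ contributes at most $Ce^{-\tau}+o(1)$, by the bound on $R_m$.

By Rellich's theorem, a subsequence converges in $\|\cdot\|_{1/2}$ to some $z\ne0$. Along it, $R_m\to z$ weakly in the physical norm. So $Z=r^{-\nu}z$ is square integrable, obeys the core constraint and solves the zero-energy equation locally. Equation (18) with receding cutoffs shows that $Z\in H^1$.

Hence $Z$ is an eigenfunction of energy zero, and it is orthogonal to every $\Psi_m$:

$$0=(z,R_m)_1+A_m\int e^{2t}k_{\kappa_m}\langle\Phi_t,z\rangle\,dt .$$

By (25), the last term is at most $C|A_m|\,\|k_{\kappa_m}\|_{1/2}$, which tends to zero. The first term tends to $\|z\|_1^2>0$. This contradiction proves (26).

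We shall use the tabulated integral [21, 6.521.3]

$$\int_0^\infty rK_{is}(\kappa r)K_{is}(\kappa'r)\,dr=\frac{1}{A_s^2\,\kappa\kappa'}\,\frac{\sin s\ell}{s\sinh\ell}, \tag{27}$$

where $\ell=\ln(\kappa/\kappa')$ and $A_s^2=2\sinh(\pi s)/(\pi s)$. Combining (24), (26) and (27), every normalized eigenfunction with small $\kappa>0$ satisfies, after a choice of sign,

$$A=A_s\kappa\,[1+O(\kappa^{1/2})],\qquad\|R\|_1+\|\langle\Phi_t,R\rangle\|_{3/2}\le C\kappa^{1/2}. \tag{28}$$

### 3.2 Energy levels

We first bound the number of levels from below. Take trial functions $f(t)\Phi_t$ with $f$ supported in $[T,t_0]$. By (12) and (13),

$$Q[f\Phi_t]=\int\big[\dot f^2+(W-s^2)f^2\big]dt,\qquad W=\kappa^2e^{2t}+O(e^{-t}),$$

and $\int_T^{t_0}|W|\,dt\le C$. The Prüfer angle of the associated equation obeys $\dot\vartheta=s-(W/s)\sin^2\vartheta$, so it increases by at least $s(t_0-T)-C$.

By Sturm's oscillation theorem and the min–max principle, at least $(s/\pi)\ln(1/\kappa)-C$ levels lie below $-\kappa^2$. There are thus infinitely many levels $E_n=-\kappa_n^2$. They tend to zero and satisfy

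$$\ln(1/\kappa_n)\le\pi n/s+C. \tag{29}$$

Now take two orthonormal eigenfunctions with small $\kappa$ and $\kappa'$, and insert (24) into $(\psi,\psi')_1=0$. By (28), $|(R,R')_1|\le C\sqrt{\kappa\kappa'}$. The two cross terms have the same bound, since

$$|A\,(k_\kappa\Phi_t,R')_1|\le|A|\,\|k_\kappa\|_{1/2}\,\|\langle\Phi_t,R'\rangle\|_{3/2}\le C\sqrt{\kappa\kappa'} .$$

The main term is given by (27). For consecutive levels, with $\ell_n=\ln(\kappa_n/\kappa_{n+1})\geq0$, we obtain

$$\left|\frac{\sin s\ell_n}{s\sinh\ell_n}\right|\le C\kappa_n. \tag{30}$$

The function on the left equals one at $\ell=0$. Its only zero in $[0,3\pi/2s]$ is the simple zero $\pi/s$. Hence, for large $n$,

$$\text{either}\quad\ell_n=\frac\pi s+O(\kappa_n)\qquad\text{or}\quad\ell_n>\frac{3\pi}{2s}.$$

In both cases $\ell_n\ge\pi/2s$. The high levels are therefore nondegenerate, and $\sum_{m\ge n}\kappa_m\le C\kappa_n$.

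By (29), the partial sums of $\ell_n-\pi/s$ are bounded above. The terms of the first kind are absolutely summable, while each term of the second kind exceeds $\pi/2s$. So the second kind occurs only finitely often. The series $\sum(\ell_n-\pi/s)$ then converges, and its tail is $O(\kappa_n)$. For some $\kappa_*>0$,

$$\ln\kappa_n=\ln\kappa_*-\pi n/s+O(\kappa_n).$$

This proves Eq. (1) in both cases E and P.

### 3.3 Structural properties

By (13), replacing $\Phi_t$ with $\Phi_\infty$ in (24) changes the state by at most $C|A|\,\|k_\kappa\|_{1/2}=O(\kappa^{1/2})$. Thus

$$\|\Psi_n-\Psi_n^0\|=O(\kappa_n^{1/2}),\qquad\Psi_n^0=A_s\kappa_n\,r^{-\nu}K_{is}(\kappa_nr)\,\Phi_\infty(\omega). \tag{31}$$

In units of $1/\kappa_n$, the probability density therefore converges in $L^1$ to a limit independent of the potential. So does the pair-correlation function, which is one of its marginals. Since $\Phi_\infty$ is a sum of functions of single pairs, (31) also shows that the two-body Faddeev ansatz of [8] becomes exact for highly excited trimers.

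Equation (19) gives $\|r^2\Psi_n\|\le C\kappa_n^{-2}$, and the same bound holds for $\Psi_n^0$. The mean values of $r^2$ in the two states then differ by

$$\big(\Psi_n-\Psi_n^0,\;r^2(\Psi_n+\Psi_n^0)\big)=O(\kappa_n^{-3/2}).$$

From [21, 6.576.4], $\int_0^\infty x^3K_{is}^2\,dx=\frac23(1+s^2)\int_0^\infty xK_{is}^2\,dx$. Hence

$$|E_n|\,\langle r^2\rangle_n=\tfrac23(1+s_N^2)+O(e^{-\pi n/2s_N}). \tag{32}$$

The limit is the value familiar from the zero-range theory of trimers [2]. The r.m.s. radius of the cluster is $(\langle r^2\rangle/2N)^{1/2}$. The limiting exponents of the energies and radii are therefore

$$B_N=\frac{2\pi}{s_N},\qquad C_N=\frac{\pi}{s_N},\qquad\frac{C_N}{B_N}=\frac12. \tag{33}$$

### 3.4 Comparison with earlier calculations

For $N\ge5$, a change of variable gives $\bar\varphi_\gamma\le\gamma^{-3}\bar\varphi_1$. With $v$ and $\lambda$ as in Sec. 2.1,

$$\bar\varphi_1=c_N\int_0^{\pi/2}v\sin\alpha\cos^{\nu-4}\alpha\,d\alpha\le c_N/\lambda^2 .$$

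Put $M'=16(N-2)/(3\sqrt3)+(N-2)(N-3)/2$. Equations (7)–(9) then give

$$[(M-1)c_N]^{2/3}-\nu^2\le s_N^2\le[M'c_N]^{2/3}-(\nu-1)(\nu-2). \tag{34}$$

Both sides have the same leading term, so

$$s_N^2\sim3(2\pi)^{-1/3}N^{7/3}\approx1.626\,N^{7/3},\qquad N\to\infty .$$

This is close to the numerically extracted coefficient 1.65 quoted in [6]. Table 1 evaluates the upper bound in (34) for three of the clusters of [8].

**Table 1.** Limiting and fitted energy exponents.

| $N$ | $s_N$ from (34) | limiting $B_N$ | $B_N$ fitted in [8] |
|---|---|---|---|
| 5 | $<4.2$ | $>1.49$ | 0.278 |
| 6 | $<5.7$ | $>1.10$ | 0.198 |
| 7 | $<7.2$ | $>0.87$ | 0.149 |

The limiting exponents exceed the fitted ones by more than a factor of five. The fits, made on finitely many adiabatic levels near unitarity, thus do not represent the universal part of the spectrum.

Equation (1) also fixes the level statistics of the $l=0$ series. The ratio of consecutive spacings tends to $e^{-2\pi/s_N}$. The spacings of the unfolded levels $-(s_N/2\pi)\ln|E_n|$ tend to one, so the series is asymptotically rigid. This does not conflict with the semi-Poisson distribution of [8], which was obtained from low levels of a spectrum that includes $l>0$.

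The number of levels below $E$ is $(s_N/2\pi)|\ln|E||+O(1)$. For three bosons with the potentials considered here, this replaces the remainder $o(|\ln|E||)$ of [10,11] by a bounded one. The error term in (1) need not be optimal, since perturbation theory for $N=3$ indicates that the correction linear in the effective range vanishes at unitarity [22].

For $N\ge4$ our results concern the potential harmonic Hamiltonian only. The full Hamiltonian has bound trimers, so its continuum begins below zero and it has no discrete levels close to $E=0$. Whether the states found here survive in it as resonances is not decided by our argument. There is thus no conflict with the known absence of a four-boson Efimov effect [23].

## 4. Conclusion

We have proved the exponential dependence of cluster energies and radii on the state number, with exact exponents and explicit rates of convergence. For three bosons this establishes Efimov's geometric law for the Schrödinger equation with ordinary pair potentials, including the hard-core van der Waals potential. For all larger clusters it establishes the corresponding law within the two-body correlated model. The potential enters the leading behaviour only through the scale $\kappa_*$, which we have not computed. Finite scattering length, potentials with deeply bound dimers and the Tjon lines of the ground states lie outside the present analysis.
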